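\documentclass[a4paper,11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dd}{\mathop{}\!\mathrm{d}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\ip}[2]{\langle #1 , #2 \rangle}
\newcommand{\cof}{D^{\sharp}}
\DeclareMathOperator*{\essosc}{ess\,osc}
\DeclareMathOperator{\divg}{div}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\sgn}{sgn}
\renewcommand{\phi}{\varphi}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
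\numberwithin{equation}{section}

\begin{document}

\title[Sobolev mappings with cofactor bounds]{Continuity and Reshetnyak's theorem for Sobolev mappings with cofactor bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the basic theorems on mappings of finite distortion need only the inner distortion. Let $f \in W^{1,n-1}_{\loc}(\Omega,\R^n)$ have a locally integrable Jacobian, and suppose that its cofactor matrix satisfies
\[
\abs{\cof f(x)}^{n/(n-1)} \le K(x) J_f(x),
\]
where $\exp(\lambda K)$ is locally integrable for some $\lambda>0$. Then either $\cof f = 0$ almost everywhere, or $f$ is continuous, discrete and open, with $J_f>0$ almost everywhere. The result extends to the full subexponential range known for the outer distortion, and the Sobolev exponent, the integrability of $K$ and the modulus of continuity are all sharp. If $n\ge3$ and $\cof f \in L^{n/(n-1)}_\loc$, the threshold drops to the integrability of $\exp(\lambda K^{\gamma})$ with $\gamma = 1-(n-1)^{-2}$, which is again sharp. The proofs rest on a unique continuation theorem for the Jacobian, obtained by viewing the inverse of $f$ as a multiple-valued Sobolev map.
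\end{abstract}

\maketitle

\section{Introduction}

Let $\Omega \subset \R^n$, $n \ge 2$, be a domain. This article concerns mappings $f \in W^{1,n-1}_\loc(\Omega,\R^n)$ for which
\begin{equation}\label{eq:inner}
\abs{\cof f(x)}^{\frac{n}{n-1}} \le K(x) J_f(x) \qquad \text{for a.e.\ } x \in \Omega.
\end{equation}
Here $\cof f$ is the cofactor matrix of $Df$, $J_f=\det Df$, matrices carry the operator norm, and $K \colon \Omega \to [1,\infty)$ is measurable. The least possible value of $K^{n-1}$ is the \emph{inner distortion} $K_I$ of $f$. We measure the size of $K$ by an increasing homeomorphism $\Psi$ of $[0,\infty)$ with
\begin{equation}\label{eq:Psi}
\lim_{t \to \infty} \frac{\Psi(t)}{\log t} = \infty
\qquad\text{and}\qquad
\int_1^\infty \frac{\Psi(t)}{t^2} \dd t = \infty .
\end{equation}
The model case is $\Psi(t)=\lambda t$ with $\lambda > 0$. Our main result is as follows.

\begin{thm}\label{thm:main}
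Let $f \in W^{1,n-1}_\loc(\Omega,\R^n)$ satisfy \eqref{eq:inner}. Suppose that $J_f \in L^1_\loc(\Omega)$ and $\exp(\Psi(K)) \in L^1_\loc(\Omega)$, where $\Psi$ satisfies \eqref{eq:Psi}. Then exactly one of the following holds.
\begin{enumerate}
\item[(i)] $\cof f = 0$ a.e.\ in $\Omega$.
\item[(ii)] $J_f > 0$ a.e.\ in $\Omega$, and $f$ has a representative which is continuous, sense-preserving, discrete and open, and maps null sets to null sets.
\end{enumerate}
If $\Psi(t) = \lambda t$, then in case \textup{(ii)} we have, at every $x_0 \in \Omega$,
\begin{equation}\label{eq:modulus}
\sup_{\abs{x-x_0}<r}\abs{f(x)-f(x_0)} = O\bigl(\log^{-\lambda/n}(1/r)\bigr) \qquad \text{as } r \to 0.
\end{equation}
\end{thm}

The theorem fails if the integral in \eqref{eq:Psi} converges, and the rate \eqref{eq:modulus} is attained. For $n \ge 3$, it also fails in $W^{1,p}_\loc$ for every $p<n-1$, even with $K \equiv 1$. Nothing can be said about continuity in case (i), which for $n\ge3$ contains every Sobolev map of the form $(\phi,0,\dots,0)$.

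\subsection{Outer and inner distortion}
The theory of mappings of finite distortion \cite{IM,HK} is built on the \emph{outer} distortion inequality
\begin{equation}\label{eq:outer}
\abs{Df(x)}^n \le K(x) J_f(x) \qquad \text{for a.e.\ } x \in \Omega.
\end{equation}
For bounded $K$, Reshetnyak \cite{Re} proved that non-constant $W^{1,n}_\loc$-solutions of \eqref{eq:outer} are continuous, discrete and open. For exponentially integrable $K$, continuity is due to Iwaniec, Koskela and Onninen \cite{IKO}, and discreteness and openness to Kauhanen, Koskela and Mal\'y \cite{KKM}. The divergence condition in \eqref{eq:Psi} was identified in \cite{KKMOZ}, and the modulus of continuity was determined in \cite{KOmod,OZmod}. More recently, Kangasniemi and Onninen \cite{KO} found the sharp continuity theorem for $W^{1,n}_\loc$-solutions of \eqref{eq:outer} with an additive defect; see \cite{KOZ} for the accompanying topological results.

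In all of these works the entire derivative is bounded in terms of a null Lagrangian, and continuity comes from an oscillation estimate in which $\abs{Df}$ must lie in or very near $L^n$. Inequality \eqref{eq:outer} implies \eqref{eq:inner} with the same $K$, and the two agree in the plane. For $n \ge 3$, however, \eqref{eq:inner} is weaker in two ways. It gives no information at points where $Df$ has rank at most $n-2$. Elsewhere, it gives only
\begin{equation}\label{eq:loss}
\abs{Df}^n \le K^{(n-1)^2} J_f .
\end{equation}
Thus, in dimension three, an appeal to \cite{IKO} requires the exponential integrability of $K^4$, together with the a priori knowledge that $Df = 0$ wherever $J_f = 0$.

Several parts of the theory are known to depend only on the inner distortion. These include integration by parts for the Jacobian \cite{GIOV}, weak compactness \cite{On}, and the discreteness and openness of quasilight $W^{1,n}_\loc$-mappings of finite distortion \cite{Ra}. Partial regularity under weight conditions on $K_I$ is studied in \cite{CMR}. To our knowledge, the corresponding continuity theorem has been missing. Theorem \ref{thm:main} supplies it, with exactly the threshold and the modulus of continuity of the outer theory.

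We single out two special cases. Recall that a \emph{mapping of finite distortion} is a map $f \in W^{1,1}_\loc(\Omega,\R^n)$ with $J_f \in L^1_\loc(\Omega)$ that satisfies \eqref{eq:outer} for some finite $K$.

\begin{cor}\label{cor:main}
\textup{(a)} A mapping of finite distortion with $\exp(\lambda K_I^{1/(n-1)}) \in L^1_\loc(\Omega)$ for some $\lambda>0$ has a continuous representative, which is either constant, or discrete and open.

\textup{(b)} If $f \in W^{1,n-1}_\loc(\Omega,\R^n)$ satisfies \eqref{eq:inner} with bounded $K$, and $J_f \in L^1_\loc(\Omega)$ is positive on a set of positive measure, then $f$ belongs to $W^{1,n}_\loc(\Omega,\R^n)$ and is quasiregular.
\end{cor}

\subsection{Cofactors with the natural integrability}
For \eqref{eq:inner}, the counterpart of the hypothesis $f \in W^{1,n}_\loc$ is
\begin{equation}\label{eq:natural}
f \in W^{1,n-1}_\loc(\Omega,\R^n) \qquad\text{and}\qquad \abs{\cof f} \in L^{\frac{n}{n-1}}_\loc(\Omega).
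\end{equation}
This is the class of elastic deformations introduced by M\"uller, Qi and Yan \cite{MQY}, following Ball \cite{Ba} and \v{S}ver\'ak \cite{Sv}. In it, the Jacobian has a unique continuation property as soon as the inner distortion is integrable.

\begin{thm}\label{thm:dichotomy}
Let $f$ satisfy \eqref{eq:natural} and \eqref{eq:inner} with $K \in L^{n-1}_\loc(\Omega)$. Then either $\cof f = 0$ a.e.\ in $\Omega$, or $J_f>0$ a.e.\ in $\Omega$.
\end{thm}

The exponent of integrability of $K$ cannot be lowered, even for Lipschitz maps. As for continuity, $W^{1,n}_\loc$-mappings of finite distortion need no condition on $K$ at all; see \cite{IKO}. In the class \eqref{eq:natural} a condition is needed, but a weaker one than in Theorem \ref{thm:main}.

\begin{thm}\label{thm:natural}
Let $n \ge 3$, and let $f$ satisfy \eqref{eq:natural} and \eqref{eq:inner}. If, for some $\lambda>0$,
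\[
\exp(\lambda K^{\gamma_n}) \in L^1_\loc(\Omega), \qquad \text{where}\quad \gamma_n = 1 - \frac{1}{(n-1)^2},
\]
then alternative \textup{(i)} or \textup{(ii)} of Theorem \ref{thm:main} holds. This is false if $\gamma_n$ is replaced by any smaller positive number.
\end{thm}

\subsection{The strategy of the proof}
Rather than estimating the coordinate functions of $f$ in $\Omega$, we push test functions forward to the target. This is a classical device for continuous, discrete and open maps \cite{MRV}. Our task is to use it before any of these properties is available. We start from the following identities, which express the absence of cavitation; compare \cite{Sv,MQY}.

\begin{defn}\label{def:div}
A map $f \in W^{1,n-1}_\loc(\Omega,\R^n)$ \emph{satisfies the divergence identities} if $J_f \in L^1_\loc(\Omega)$ and
\begin{equation}\label{eq:div}
\int_\Omega \eta\, (\divg V)(f)\, J_f = - \int_\Omega \ip{V(f)}{\cof f\, \nabla \eta}
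\end{equation}
for all $\eta \in C^1_c(\Omega)$ and $V \in C^1_c(\R^n,\R^n)$.
\end{defn}

\begin{prop}\label{prop:div}
Let $f \in W^{1,n-1}_\loc(\Omega,\R^n)$ with $J_f \in L^1_\loc(\Omega)$. If
\begin{equation}\label{eq:tail}
\liminf_{t \to \infty}\; t^{\frac{1}{n-1}} \int_{E \cap \{\abs{\cof f}>t\}} \abs{\cof f} = 0
\end{equation}
for every compact $E \subset \Omega$, then $f$ satisfies the divergence identities.
\end{prop}

This is a variant of results of Giannetti, Iwaniec, Onninen and Verde \cite{GIOV}, and the idea of applying the isoperimetric inequality on a Whitney decomposition is theirs. We give a full proof of the form that we need.

The core of the article is the next theorem. Given $x_0 \in \Omega$, write $B(r) = \B^n(x_0,r)$, let $k(\rho)^{n-1}$ be the mean value of $K^{n-1}$ over $\partial B(\rho)$, and set
\[
\Lambda(r,R) = \int_r^R \frac{\dd \rho}{\rho\, k(\rho)} .
\]

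\begin{thm}\label{thm:core}
Suppose that $f$ satisfies the divergence identities and \eqref{eq:inner} with $K \in L^{n-1}_\loc(\Omega)$, and that $\cof f$ does not vanish a.e. Then $J_f>0$ a.e.\ in $\Omega$. Moreover, let $0<r<R$ with $B(2R) \Subset \Omega$, and let $f_i$ be a coordinate function of $f$. If $\Lambda(r,R) \ge 1$, then
\begin{equation}\label{eq:osc1}
\Bigl[\essosc_{B(r)} f_i\Bigr]^n \le C(n)\, e^{-n\Lambda(r,R)} \int_{B(R)} J_f .
\end{equation}
If $n \ge 3$, then for any value of $\Lambda(r,R)$,
\begin{equation}\label{eq:osc2}
\Bigl[\essosc_{B(r)} f_i\Bigr]^n \le C(n)\, \Lambda(r,R)^{-n(n-2)} \int_{B(2R) \setminus B(R)} \abs{\cof f}^{\frac{n}{n-1}} .
\end{equation}
\end{thm}

For the first claim, we restrict $f$ to the set $P=\{J_f>0\}$. Its inverse is then, after a truncation of the multiplicity, a multiple-valued $W^{1,n}$-map in the sense of Almgren. The Jacobian is a null Lagrangian also for such maps, and changing variables in this fact shows that the characteristic function of $P$ has zero gradient. The oscillation estimates follow by slicing the target with hyperplanes. Neither of them involves $\abs{Df}$.

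\subsection{The structure of this article}
Section \ref{sect:prelims} collects the tools that we use. Proposition \ref{prop:div} is proved in Section \ref{sect:div}, and Theorem \ref{thm:core} in Section \ref{sect:core}. The main results are deduced in Section \ref{sect:main}, and Section \ref{sect:examples} contains the examples that show their sharpness.

\section{Preliminaries}\label{sect:prelims}

We write $n' = n/(n-1)$, $m_n$ for Lebesgue measure, and $\omega_n = m_n(\B^n)$. The mean value of $\phi$ over a ball $B$ is $\phi_B$, the concentric dilate of $B$ by a factor $c$ is $cB$, and $M$ is the uncentered Hardy--Littlewood maximal operator. The cofactor matrix is normalized by $\cof f = J_f\, Df^{-T}$ where $J_f \ne 0$.

Suppose that \eqref{eq:inner} holds. Then $J_f \ge 0$ a.e., and $\cof f = 0$ a.e.\ on $\{J_f=0\}$. Where $J_f>0$, the inequality reads
\begin{equation}\label{eq:inverse}
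\abs{Df^{-1}}^n J_f \le K^{n-1},
\end{equation}
with $Df^{-1}$ the inverse matrix of $Df$. Since $\abs{Df} \le J_f \abs{Df^{-1}}^{n-1}$, this gives \eqref{eq:loss} on $\{J_f>0\}$.

\subsection{Push-forwards}
By the Lusin approximation of Sobolev maps by $C^1$-maps \cite[Section 6.6]{EG}, the set $\{J_f>0\}$ agrees up to a null set with a disjoint union $P = \bigcup_{l=1}^\infty P_l$ of compact sets, on each of which $f$ and $Df$ coincide with a $C^1$-diffeomorphism and its derivative. For a Borel function $\phi$ on $\Omega$, put
\[
f_*\phi(y) = \sum_{x \in P \cap f^{-1}\{y\}} \phi(x).
\]
Changing variables on each $P_l$ gives
\begin{equation}\label{eq:area}
\int_{\R^n} f_*\phi = \int_P \phi\, J_f
\end{equation}
whenever $\phi \ge 0$ or $\phi J_f \in L^1(P)$. In particular, $P \cap f^{-1}(N)$ is a null set for every null set $N$. If $J_f \in L^1_\loc(\Omega)$, then for a.e.\ $y$ the set $P \cap f^{-1}\{y\}$ is locally finite in $\Omega$.

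\subsection{Inequalities for Sobolev functions}
We use three classical inequalities. The first is Morrey's inequality in the form
\begin{equation}\label{eq:morrey}
\norm{v}_{L^\infty}^n \le C(n)\, \bigl[m_{n-1}(\{v \ne 0\})\bigr]^{\frac{1}{n-1}} \int_{\R^{n-1}} \abs{\nabla v}^n, \qquad v \in W^{1,n}(\R^{n-1}).
\end{equation}
For $n \ge 3$, it is also a consequence of the superlevel Sobolev inequality of \cite[Proposition 1.7]{KO}. The second follows from the P\'olya--Szeg\H{o} inequality: if $v \in W^{1,n}(\R^n)$ equals $1$ on a set of measure $V_1>0$ and vanishes outside a set of measure $V_0<\infty$, then
\begin{equation}\label{eq:PS}
\int_{\R^n} \abs{\nabla v}^n \ge n\omega_n \Bigl( \frac1n \log \frac{V_0}{V_1} \Bigr)^{1-n}.
\end{equation}
The third is the critical Hardy inequality
\begin{equation}\label{eq:hardy}
\int_{\{\abs{y}<1/e\}} \frac{\abs{v(y)}^n}{\abs{y}^n \log^n (1/\abs{y})} \dd y \le C(n) \norm{v}^n_{W^{1,n}(\R^n)} .
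\end{equation}

We also need the isoperimetric inequality for a pair of maps.

\begin{lemma}\label{lem:isop}
Let $U \subset \R^n$ be an open ball with finitely many closed balls removed, and let $v,w \in C^1(\R^n,\R^n)$. Then
\[
\Bigl| \int_U (J_v - J_w) \Bigr| \le C(n) \Bigl( \int_{\partial U \cap \{v \ne w\}} \bigl( \abs{\cof v} + \abs{\cof w} \bigr) \dd \cH^{n-1} \Bigr)^{n'} .
\]
\end{lemma}

\begin{proof}
Let $d_v(y)$ be the sum of $\sgn J_v$ over $U \cap v^{-1}\{y\}$, and let $d = d_v - d_w$. This is an integer-valued $L^1$-function with integral $\int_U (J_v-J_w)$. For $V \in C^1_c(\R^n,\R^n)$, the area formula and Stokes' theorem give
\[
\int_{\R^n} d \divg V = \int_{\partial^* U} \bigl( \ip{V(v)}{\cof v\, \nu} - \ip{V(w)}{\cof w\, \nu} \bigr) \dd \cH^{n-1},
\]
where $\partial^*U$ is the reduced boundary and $\nu$ is the outer normal. The vector $\cof v\,\nu$ depends only on the tangential derivatives of $v$, so the last integrand vanishes $\cH^{n-1}$-a.e.\ on $\{v=w\}$. Hence the total variation of $d$ is at most the boundary integral in the statement. Since $\abs{d} \le \abs{d}^{n'}$, the Sobolev inequality for $BV$-functions completes the proof.
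\end{proof}

\subsection{Multiple-valued maps}
Let $\cA_Q$ be the space of unordered $Q$-tuples of points of $\R^n$, with the distance $\min_\sigma \sum_i \abs{a_i - b_{\sigma(i)}}$, where $\sigma$ runs over all permutations. We use two facts from Almgren's theory, as presented by De Lellis and Spadaro.

\begin{enumerate}
\item[(Q1)] An $L$-Lipschitz map from a subset of $\R^n$ to $\cA_Q$ has a $C(n,Q)L$-Lipschitz extension $u$ to $\R^n$. Such a map is differentiable a.e., and its differential consists of $Q$ matrices $Du_1,\dots,Du_Q$; see \cite[Theorems 1.7 and 1.13]{DS1}.
\item[(Q2)] If $u \colon \R^n \to \cA_Q$ is Lipschitz and constant outside a bounded set, then $\int_{\R^n} \sum_i \det Du_i = 0$.
\end{enumerate}

Fact (Q2) is a special case of \cite[Theorem 2.1]{DS2}, which states that the push-forward of a Lipschitz domain under $u$ commutes with the boundary operator. Indeed, the push-forward of a large ball is then a compactly supported $n$-current without boundary, and so it vanishes on the volume form.

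\section{Proof of Proposition \ref{prop:div}}\label{sect:div}

The proposition reduces to a statement about compactly supported maps.

\begin{lemma}\label{lem:zero}
Let $u \in W^{1,n-1}(\R^n,\R^n)$ have compact support, and let $h = \abs{\cof u}$. If $J_u \in L^1(\R^n)$ and $\liminf_{t \to \infty} t^{1/(n-1)} \int_{\{h>t\}} h = 0$, then $\int_{\R^n} J_u = 0$.
\end{lemma}

\begin{proof}
By \cite[Section 6.6]{EG}, there are $C^1$-maps $v_j$, supported in a fixed closed ball $S \supset \spt u$, such that $v_j \to u$ in $W^{1,n-1}$ and $m_n(\{v_j \ne u\}) \to 0$. Then $h_j := \abs{\cof v_j} \to h$ in $L^1$, and $\int J_{v_j} = 0$. Fix $t \ge 1$, an index $k$, and $\eps>0$. Put
\[
W = \{Mh>t\}, \quad Z = \{u \ne v_k\}, \quad g = (1+h+h_k) \mathbf{1}_Z, \quad \beta = m_n(W) + \norm{g}_{L^1}.
\]
In this proof, $C$ depends only on $n$.

We first choose a covering. Let $\delta(x) = \max(\eps, \dist(x, \R^n \setminus W)/100)$. By the $5r$-covering lemma, $S$ is covered by finitely many balls $B_i = \B^n(x_i,\delta_i)$, $\delta_i = \delta(x_i)$, such that the balls $\frac15 B_i$ are disjoint. If $10B_i$ meets $10B_l$, then $\delta_l \le \frac{11}{9}\delta_i$. Hence the balls $10B_i$ have bounded overlap, and $2B_l \subset 10B_i$ whenever $2B_l$ meets $2B_i$. Since $101B_i$ is not contained in $W$, we have $h_{10B_i} \le Ct$.

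Call $i$ \emph{good} if $\delta_i = \eps$ and $g_{10B_i} \le 1/2$, and \emph{bad} otherwise. If $\delta_i>\eps$, then $10B_i \subset W$. Therefore
\begin{equation}\label{eq:bad}
\sum_{i \text{ bad}} \delta_i^n \le C\beta .
\end{equation}

Next, let $g_j = (h_j+h_k)\mathbf{1}_{\{v_j \ne v_k\}}$, and note that $(g_j-g)^+ \to 0$ in $L^1$ as $j\to\infty$. For each $j$, choose radii $r_i \in (\delta_i,2\delta_i)$ such that
\[
\int_{\partial \B^n(x_i,r_i)} \phi \dd \cH^{n-1} \le \frac{3}{\delta_i} \int_{2B_i} \phi \qquad \text{for } \phi = h_j \text{ and } \phi = g_j .
\]
The sets $U_i = \B^n(x_i,r_i) \setminus \bigcup_{l<i} \overline{\B^n(x_l,r_l)}$ are disjoint and cover almost all of $S$. For both choices of $\phi$, we have $\int_{\partial U_i} \phi \dd\cH^{n-1} \le C \delta_i^{n-1} \phi_{10B_i}$. We apply Lemma \ref{lem:isop} to the pairs $(v_j,0)$ and $(v_j,v_k)$. As $j \to \infty$, this gives
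\begin{align*}
\Bigl| \int_{U_i} J_{v_j} \Bigr| &\le C t^{n'} \delta_i^n + o(1) && \text{for all } i,\\
\Bigl| \int_{U_i} (J_{v_j} - J_{v_k}) \Bigr| &\le C \delta_i^n (g_{10B_i})^{n'} + o(1) \le C\int_{10B_i} g + o(1) && \text{for good } i.
\end{align*}
Let $G$ be the union of the sets $U_i$ with $i$ good. Summing over $i$, and using $\int J_{v_j}=0$ and \eqref{eq:bad}, we obtain
\[
\Bigl| \int_G J_{v_k} \Bigr| \le C t^{n'} \beta + o(1).
\]

Every point of $G \cap Z$ lies in a ball of radius $10\eps$ of which $Z$ occupies at most one half. By the density theorem, $m_n(G \cap Z) \to 0$ as $\eps \to 0$, uniformly in $j$. Moreover, $J_{v_k}$ is bounded and equals $J_u$ a.e.\ outside $Z$, and $m_n(S \setminus (G \setminus Z)) \le C\beta$ by \eqref{eq:bad}. Letting $j \to \infty$ and then $\eps \to 0$, we arrive at
\[
\Bigl| \int_{\R^n} J_u \Bigr| \le C t^{n'}\beta + \sup_{m_n(E) \le C\beta} \int_E \abs{J_u} .
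\]
As $k \to \infty$, the number $\beta$ tends to $m_n(W)$. The weak type estimate for $M$ gives
\[
t^{n'} m_n(W) \le C t^{\frac{1}{n-1}} \int_{\{h>t/2\}} h ,
\]
and the claim follows by letting $t \to \infty$ along a suitable sequence.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:div}]
By linearity and symmetry, we may take $V = \psi e_1$ with $\psi \in C^1_c(\R^n)$. Choose $\chi \in C^\infty_c(\Omega \times \R^n)$ equal to $1$ near $\spt \eta \times \spt \psi$, and define
\[
\Theta(x,y) = \bigl( \eta(x)\psi(y),\, \chi(x,y) y_2, \dots, \chi(x,y) y_n \bigr), \qquad u(x) = \Theta(x,f(x)).
\]
Then $u$ is a compactly supported $W^{1,n-1}$-map, and
\[
J_u = \eta\, (\partial_1 \psi)(f) J_f + \psi(f) \ip{e_1}{\cof f\, \nabla \eta} \in L^1 .
\]
Since $Du = D_x\Theta + D_y\Theta\, Df$ and $D\Theta$ is bounded, we have $\abs{\cof u} \le C \max(\abs{\cof f}, b)$ with $b = 1+\abs{Df}^{n-2}\in L^{n'}_\loc(\Omega)$. On a compact set, $t^{1/(n-1)} \int_{\{b>t\}} b \le \int_{\{b>t\}} b^{n'} \to 0$ as $t\to\infty$. Together with \eqref{eq:tail}, this shows that Lemma \ref{lem:zero} applies to $u$. Its conclusion is \eqref{eq:div}.
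\end{proof}

\section{Proof of Theorem \ref{thm:core}}\label{sect:core}

In this section, $f$ and $K$ are as in Theorem \ref{thm:core}.

\subsection{Sobolev regularity in the target}
For $\eta \ge 0$, let $\eta^\vee(y)$ be the supremum of $\eta$ over $P \cap f^{-1}\{y\}$, with $\eta^\vee(y)=0$ if this set is empty.

\begin{lemma}\label{lem:push}
If $\eta \in C^1_c(\Omega)$, then $f_*\eta \in W^{1,1}(\R^n)$, with
\begin{equation}\label{eq:grad}
\nabla f_*\eta = f_*(Df^{-T} \nabla \eta) \qquad\text{and}\qquad \int_{\R^n} \abs{\nabla f_*\eta} \le \int_\Omega \abs{\cof f}\abs{\nabla \eta}.
\end{equation}
If also $\eta \ge 0$, then both $v = (f_*\eta^n)^{1/n}$ and $v = \eta^\vee$ belong to $W^{1,n}(\R^n)$ and satisfy
\begin{equation}\label{eq:energy}
\int_{\R^n} \abs{\nabla v}^n \le \int_\Omega K^{n-1} \abs{\nabla \eta}^n .
\end{equation}
\end{lemma}

\begin{proof}
Both integrands in \eqref{eq:div} vanish a.e.\ outside $P$. By \eqref{eq:area}, the identity \eqref{eq:div} therefore says that the integrable field $f_*(Df^{-T}\nabla\eta)$ is the weak gradient of $f_*\eta$. This proves \eqref{eq:grad}.

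Let $\eta \ge 0$ and $\xi = \abs{Df^{-T}\nabla \eta}$. For integers $m \ge n$, set $v_m = (f_*\eta^m)^{1/m}$. These functions decrease a.e.\ to $\eta^\vee$, and $v_n \in L^n(\R^n)$ by \eqref{eq:area}. For $\eps>0$, \eqref{eq:grad} and H\"older's inequality for sums give
\[
\bigl| \nabla (f_*\eta^m + \eps)^{\frac1m} \bigr| \le (f_*\eta^m+\eps)^{\frac1m-1} f_*(\eta^{m-1}\xi) \le (f_*\xi^m)^{\frac1m} \le (f_*\xi^n)^{\frac1n}.
\]
By \eqref{eq:area} and \eqref{eq:inverse}, we have $\int f_*\xi^n \le \int K^{n-1}\abs{\nabla\eta}^n$. Letting $\eps \to 0$ proves the claim for every $v_m$, and letting $m \to \infty$ proves it for $\eta^\vee$.
\end{proof}

\subsection{Unique continuation}
The following lemma says that the set $P$ has no boundary in $\Omega$.

\begin{lemma}\label{lem:ucp}
For every $\zeta \in C^\infty_c(\Omega,\R^n)$, we have $\int_P J_\zeta = 0$.
\end{lemma}

\begin{proof}
We begin by cutting off the set where the multiplicity is large. Let $F(y) = P \cap f^{-1}\{y\} \cap \spt \zeta$. Choose a non-negative $\theta \in C^\infty_c(\Omega)$ equal to $1$ on $\spt\zeta$, and let $w = (f_*\theta^n)^{1/n}$. Then $w \in W^{1,n}(\R^n)$ and $\# F \le w^n$. Fix a Lipschitz function $\tau \colon [0,\infty) \to [0,1]$ which is $1$ on $[0,1/2]$ and $0$ on $[1,\infty)$. For a positive integer $Q$, set
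\[
\chi(y) = \chi_Q(y) = \tau\bigl(Q^{-1/n} w(y)\bigr)\, \tau(\abs{y}/Q).
\]
As $Q \to \infty$, we have $\chi_Q \to 1$ a.e., and
\begin{equation}\label{eq:cutoff}
\int_{\R^n} w^n \abs{\nabla \chi_Q}^n \le C \int_{\{2w \ge Q^{1/n}\}} \abs{\nabla w}^n + \frac{C}{Q^n} \int_{\R^n} w^n \longrightarrow 0 .
\end{equation}

Fix $Q$. If $\chi(y) \ne 0$, then $\#F(y) < Q$, and we let $u(y) \in \cA_Q$ consist of the points $\chi(y)\zeta(x)$, $x \in F(y)$, completed with copies of the origin. If $\chi(y)=0$, we let $u(y)$ consist of $Q$ copies of the origin. For $x \in F(y)$, put
\[
A(x) = \chi(y) D\zeta(x) Df(x)^{-1} + \zeta(x) \otimes \nabla \chi(y), \qquad \Gamma(y) = \sum_{x \in F(y)} \abs{A(x)} .
\]
The function $\Gamma$ vanishes a.e.\ on $\{\chi=0\}$, and elsewhere its sum has fewer than $Q$ terms. Hence $\Gamma$ has compact support, and $\Gamma \in L^n(\R^n)$ by \eqref{eq:inverse}, \eqref{eq:area} and \eqref{eq:cutoff}. We claim that
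\begin{equation}\label{eq:null}
\int_{\R^n} \sum_{x \in F(y)} \det A(x) \dd y = 0 .
\end{equation}

To see this, let $B$ be a closed ball centered at the origin and containing $\zeta(\Omega)$. Let $\psi$ be a polynomial with rational coefficients such that $\psi(0)=0$ and $\abs{\nabla\psi} \le 1$ on $B$, and let $\psi_m$ be its homogeneous part of degree $m$. The sum of $\psi$ over the points of $u(y)$ is the value at $y$ of the bounded function
\[
u_\psi = \sum_{m \ge 1} \chi^m f_*(\psi_m \circ \zeta).
\]
By Lemma \ref{lem:push}, $u_\psi$ has a representative which is absolutely continuous on almost all lines parallel to the axes. By the product rule and \eqref{eq:grad}, its gradient is $\sum_{x \in F(y)} A(x)^T \nabla\psi(\chi(y)\zeta(x))$. Thus $u_\psi \in W^{1,n}(\R^n)$ and $\abs{\nabla u_\psi} \le \Gamma$. Consequently,
\[
\abs{u_\psi(y) - u_\psi(y')} \le C(n) \abs{y-y'} \bigl( M\Gamma(y) + M\Gamma(y') \bigr)
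\]
for all $y,y'$ outside a null set, which we may take to be independent of $\psi$. Our polynomials are uniformly dense among the $1$-Lipschitz functions on $B$ that vanish at the origin. By Kantorovich duality, the supremum over $\psi$ of the left side is therefore the distance between $u(y)$ and $u(y')$.

It follows that, for $s>0$, the map $u$ is $Cs$-Lipschitz on a subset of full measure of $E_s=\{M\Gamma \le s\}$. Let $u^s$ be an extension given by (Q1). The complement of $E_s$ is bounded, so (Q2) applies to $u^s$.

We now identify $Du^s$ on $E_s$. Let $g_l$ be the inverse of the diffeomorphism associated with $P_l$. Up to a null set, $\{\chi \ne 0\}$ splits into countably many measurable sets, on each of which $F(y) = \{g_l(y) : l \in L\}$ for a fixed finite set $L$. On such a set, $u$ consists of the Sobolev maps $\chi\, (\zeta \circ g_l)$, $l \in L$, and of zeros. Comparing approximate differentials at density points, we see that at a.e.\ $y \in E_s$ the non-zero matrices among the $Du^s_i(y)$ are precisely the non-zero matrices among the $A(x)$, $x \in F(y)$. By (Q2), the absolute value of the integral in \eqref{eq:null} is thus at most
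\[
C(n,Q) \int_{\{M\Gamma>s\}} (s^n + \Gamma^n).
\]
Since $M\Gamma \in L^n(\R^n)$, this tends to zero as $s \to \infty$, and \eqref{eq:null} follows.

Finally, the second term of $A(x)$ has rank at most one, so that
\[
\Bigl| \det A(x) - \chi(y)^n \frac{J_\zeta(x)}{J_f(x)} \Bigr| \le C \abs{\nabla\chi(y)} \abs{Df(x)^{-1}}^{n-1},
\]
where $C$ depends only on $n$ and $\zeta$. By \eqref{eq:null}, \eqref{eq:area}, H\"older's inequality and \eqref{eq:inverse},
\[
\Bigl| \int_P \chi_Q(f)^n J_\zeta \Bigr| \le C \Bigl( \int_{\R^n} w^n \abs{\nabla\chi_Q}^n \Bigr)^{\frac1n} \Bigl( \int_{\spt\zeta} K^{n-1} \Bigr)^{\frac{n-1}{n}} .
\]
Since $\chi_Q(f) \to 1$ a.e.\ in $P$, the lemma follows from \eqref{eq:cutoff} by letting $Q\to\infty$.
\end{proof}

Given $\eta \in C^\infty_c(\Omega)$, choose $\theta \in C^\infty_c(\Omega)$ equal to $1$ near $\spt\eta$. The map $\zeta = (\eta, \theta x_2, \dots, \theta x_n)$ has $J_\zeta = \partial_1 \eta$, and hence $\int_P \partial_1\eta = 0$. The same applies to the other partial derivatives. As $\Omega$ is connected, $\mathbf{1}_P$ is a.e.\ constant. We assumed that $\cof f$ does not vanish a.e., so $P$ is not a null set. Hence $J_f>0$ a.e., which is the first claim of Theorem \ref{thm:core}.

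\subsection{The oscillation estimates}
We may take $i=1$. Write $E(\rho) = f(P \cap B(\rho))$, and note that $0<m_n(E(\rho)) \le \int_{B(\rho)} J_f$ by \eqref{eq:area}.

Let $\eta \in C^1_c(B(R))$ satisfy $0 \le \eta \le 1$ and $\eta = 1$ on $B(r)$. Then $\eta^\vee = 1$ on $E(r)$ and $\eta^\vee = 0$ outside $E(R)$. We take $\eta$ radial, and let its radial derivative approximate $-[\Lambda(r,R)\rho k(\rho)]^{-1}$ boundedly and a.e.\ on $(r,R)$. By \eqref{eq:energy}, this shows that
\begin{equation}\label{eq:cap}
\inf_\eta \int_{\R^n} \abs{\nabla \eta^\vee}^n \le n\omega_n \Lambda(r,R)^{1-n}.
\end{equation}
Comparing with \eqref{eq:PS}, we obtain
\begin{equation}\label{eq:volume}
m_n(E(r)) \le e^{-n\Lambda(r,R)}\, m_n(E(R)).
\end{equation}

To pass from volume to oscillation, let $I$ be the open interval between the essential infimum and the essential supremum of $f_1$ on $B(r)$, and let $H_s = \{y \in \R^n : y_1 = s\}$. The next lemma takes the place of the connectedness of $f(B(r))$.

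\begin{lemma}\label{lem:slice}
For a.e.\ $s \in I$, we have $\cH^{n-1}(E(r) \cap H_s)>0$.
\end{lemma}

\begin{proof}
Let $N \subset I$ be a compact set of levels for which this fails. By Fubini's theorem, $E(r) \cap \{y_1 \in N\}$ is a null set. Since $P$ has full measure, $B(r) \cap f_1^{-1}(N)$ is a null set as well. Let $\Phi(s) = m_1(N \cap (-\infty,s))$. By the chain rule, $\Phi \circ f_1$ has zero gradient in $B(r)$, and so is a.e.\ constant there. But it takes each of the values $0$ and $m_1(N)$ on a set of positive measure. Hence $m_1(N)=0$.
\end{proof}

Let $a(s) = \cH^{n-1}(E(R) \cap H_s)$. For a.e.\ $s \in I$, the restriction of $\eta^\vee$ to $H_s$ is a $W^{1,n}$-function with essential supremum $1$, by Lemma \ref{lem:slice}, and it vanishes outside a set of measure $a(s)$. We apply \eqref{eq:morrey}, integrate in $s$, and use \eqref{eq:cap}. The result is
\begin{equation}\label{eq:key}
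\int_I a(s)^{-\frac{1}{n-1}} \dd s \le C(n) \Lambda(r,R)^{1-n}.
\end{equation}

By H\"older's inequality,
\[
m_1(I)^n \le \Bigl( \int_I a^{-\frac{1}{n-1}} \Bigr)^{n-1} \int_I a \le C(n) \Lambda(r,R)^{-(n-1)^2} m_n(E(R)).
\]
If $\Lambda(r,R) \ge 1$, choose $\rho \in (r,R]$ with $\Lambda(r,\rho) = 1$. The last estimate for the pair $(r,\rho)$, together with \eqref{eq:volume} for the pair $(\rho,R)$, proves \eqref{eq:osc1}.

Now let $n \ge 3$. Choose a non-negative $\theta \in C^1_c(B(2R))$ with $\theta = 1$ on $B(R)$ and $\abs{\nabla\theta} \le 2/R$. Since $f_*\theta \ge 1$ on $E(R)$, the $W^{1,1}$-Sobolev inequality in the hyperplanes $H_s$ and \eqref{eq:grad} give
\[
\int_\R a^{\frac{n-2}{n-1}} \le C(n) \int_{\R^n} \abs{\nabla f_*\theta} \le C(n) \Bigl( \int_{B(2R) \setminus B(R)} \abs{\cof f}^{n'} \Bigr)^{\frac{1}{n'}} .
\]
Another application of H\"older's inequality yields
\[
m_1(I)^{n-1} \le \Bigl( \int_I a^{-\frac{1}{n-1}} \Bigr)^{n-2} \int_I a^{\frac{n-2}{n-1}} .
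\]
Inserting the previous estimate and \eqref{eq:key}, and raising to the power $n'$, we obtain \eqref{eq:osc2}. This completes the proof of Theorem \ref{thm:core}.

\section{Proofs of Theorems \ref{thm:main}, \ref{thm:dichotomy} and \ref{thm:natural}}\label{sect:main}

Once continuity and $J_f>0$ are known, the topological conclusions follow by the method of Manfredi and Villamor \cite{MV} and of Onninen and Zhong \cite{OZ}. Since $f$ is not assumed to lie in $W^{1,n}_\loc$, we give the details.

\begin{lemma}\label{lem:top}
Let $f$ be continuous, with $J_f>0$ a.e. Suppose that $f$ satisfies the divergence identities and \eqref{eq:inner}, where $K \in L^p_\loc(\Omega)$ for every $p<\infty$. Then $f$ is sense-preserving, discrete and open, and maps null sets to null sets.
\end{lemma}

\begin{proof}
Let $D \Subset \Omega$ be open, let $B$ be a closed ball centered at $y$ and disjoint from $f(\partial D)$, and let $\psi$ be a smooth function supported in $B$ with integral $1$. Choose $\eta \in C^\infty_c(D)$ equal to $1$ near $D \cap f^{-1}(B)$, and $V \in C^\infty_c(\R^n,\R^n)$ with $\divg V = \psi$ near $f(\overline D)$. The mollifications of $f$ satisfy \eqref{eq:div}, and converge to $f$ both uniformly on $\overline D$ and in $W^{1,n-1}(D)$. For them, the left side of \eqref{eq:div} eventually equals $\deg(f,D,y)$, while the right side converges. Since $f$ also satisfies \eqref{eq:div},
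\begin{equation}\label{eq:degree}
\deg(f,D,y) = \int_D \psi(f) J_f .
\end{equation}
Taking $\psi \ge 0$ with $\psi(y)>0$, we see that the degree is positive if $y \in f(D)$. That is, $f$ is sense-preserving.

We next show that every fiber of $f$ is totally disconnected. It suffices to consider $f^{-1}\{0\}$, which is a null set since $J_f>0$ a.e. Let
\[
G = \frac{\mathbf{1}_{\{0<\abs{f}<1/e\}}}{\abs{f} \log(1/\abs{f})}.
\]
By Lemma \ref{lem:push}, we may apply \eqref{eq:hardy} to $(f_*\eta^n)^{1/n}$ for any non-negative $\eta \in C^1_c(\Omega)$. With \eqref{eq:area}, this shows that $G^n J_f \in L^1_\loc(\Omega)$. Fix $p \in (n-1,n)$. Then $G\abs{Df} \in L^p_\loc(\Omega)$ by \eqref{eq:loss} and H\"older's inequality. Let $\tau_m$ be the truncation to the interval $[\exp(-e^m), 1/e]$, and let $u_m = m^{-1}\log\log(1/\tau_m(\abs{f}))$. Then $0 \le u_m \le 1$, $u_m = 1$ near $f^{-1}\{0\}$, $u_m \to 0$ a.e., and $\abs{\nabla u_m} \le G\abs{Df}/m$. Hence $f^{-1}\{0\}$ has zero $p$-capacity, and therefore zero $\cH^1$-measure \cite[Section 4.7]{EG}. In particular, it is totally disconnected.

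By the theorem of Titus and Young \cite{TY}, a continuous sense-preserving map with totally disconnected fibers is discrete and open.

Finally, let $D \Subset \Omega$ be a ball. By \eqref{eq:degree} and \eqref{eq:area}, we have $\deg(f,D,y) = \#(P \cap D \cap f^{-1}\{y\})$ for a.e.\ $y \notin f(\partial D)$. On the other hand, every point of $D \cap f^{-1}\{y\}$ contributes at least $1$ to the degree. Thus $f(D \setminus P) \setminus f(\partial D)$ is a null set. By discreteness, every $x \in \Omega$ lies in a ball $D$ with rational center and radius for which $f(x) \notin f(\partial D)$. Hence $f(\Omega \setminus P)$ is a null set. Null subsets of $P$ have null images by the choice of $P$.
\end{proof}

It remains to translate the integrability assumptions on $K$.

\begin{lemma}\label{lem:orlicz}
Let $\Psi$ be an increasing homeomorphism of $[0,\infty)$ that satisfies the first condition of \eqref{eq:Psi}, let $\exp(\Psi(K)) \in L^1_\loc(\Omega)$, and put $\kappa(t) = \Psi^{-1}(4n\log t)$ for $t>1$.
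\begin{enumerate}
\item[(a)] We have $K \in L^p_\loc(\Omega)$ for all $p<\infty$. At every $x_0 \in \Omega$, the bound $k(\rho) \le 2\kappa(1/\rho)$ holds for all small $\rho$ outside a set of finite $\dd\rho/\rho$-measure.
\item[(b)] If the second condition of \eqref{eq:Psi} also holds, then $\Lambda(r,R) \to \infty$ as $r \to 0$, and every solution of \eqref{eq:inner} with $J_f \in L^1_\loc(\Omega)$ satisfies \eqref{eq:tail}.
\end{enumerate}
\end{lemma}

\begin{proof}
For every $p<\infty$, we have $K^p \le C_p\, e^{\Psi(K)/2}$. This gives the first claim, and also
\begin{equation}\label{eq:large}
K^{n-1} \le C t^{-2n} e^{\Psi(K)} \qquad \text{on } \{K>\kappa(t)\}.
\end{equation}
Let $e(\rho)^{n-1}$ be the mean of $K^{n-1}\mathbf{1}_{\{K>\kappa(1/\rho)\}}$ over $\partial B(\rho)$. Then $k(\rho) \le \kappa(1/\rho) + e(\rho)$, and \eqref{eq:large} shows that $e(\rho)^{n-1}$ is integrable near $0$ with respect to $\dd\rho/\rho$. Thus $e \le 1$ outside a set of finite $\dd\rho/\rho$-measure, and (a) follows.

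By Fubini's theorem, the second condition of \eqref{eq:Psi} is equivalent to the divergence of $\int^\infty \dd s/\Psi^{-1}(s)$, that is, to
\begin{equation}\label{eq:diverge}
\int_2^\infty \frac{\dd t}{t\kappa(t)} = \infty .
\end{equation}
With (a), this gives $\Lambda(r,R) \to \infty$. Now let $h = \abs{\cof f}$, and let $E\subset\Omega$ be compact. By Fubini's theorem and \eqref{eq:inner},
\[
\int_2^\infty t^{\frac{1}{n-1}} \Bigl( \int_{E \cap \{h>t,\ K \le \kappa(t)\}} h \Bigr) \frac{\dd t}{t\kappa(t)} \le (n-1) \int_E \frac{h^{n'}}{K} \le (n-1)\int_E J_f < \infty .
\]
On the other hand, \eqref{eq:inner}, H\"older's inequality and \eqref{eq:large} give
\[
\int_{E \cap \{K>\kappa(t)\}} h \le \Bigl( \int_E J_f \Bigr)^{\frac{1}{n'}} \Bigl( \int_{E \cap \{K>\kappa(t)\}} K^{n-1} \Bigr)^{\frac1n} \le C t^{-2}.
\]
In view of \eqref{eq:diverge}, these two estimates imply \eqref{eq:tail}.
\end{proof}

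\begin{proof}[Proof of Theorem \ref{thm:main}]
The two alternatives exclude each other, so suppose that (i) fails. By Lemma \ref{lem:orlicz} and Proposition \ref{prop:div}, Theorem \ref{thm:core} applies. Hence $J_f>0$ a.e. Since $\Lambda(r,R) \to \infty$, estimate \eqref{eq:osc1} shows that the essential oscillation of each $f_i$ over $\B^n(x_0,r)$ tends to zero with $r$, at every $x_0$. This implies that $f$ has a continuous representative; see \cite[Lemma 4.2]{KO}. Lemma \ref{lem:top} gives the rest of (ii).

Let now $\Psi(t) = \lambda t$, and fix a small $R$. Put $\ell(\rho) = (n/\lambda)\log(1/\rho)$, and let $e(\rho)^{n-1}$ be the mean of $[(K-\ell(\rho))^+]^{n-1}$ over $\partial B(\rho)$. Since
\[
[(K-\ell(\rho))^+]^{n-1} \le C e^{\lambda (K - \ell(\rho))} = C\rho^n e^{\lambda K},
\]
we have $\int_0^R e(\rho)^{n-1} \dd\rho/\rho<\infty$. From $k \le \ell+e$, we get $1/k \ge 1/\ell - e/\ell^2$. The function $e/\ell^2 \le (1+e^{n-1})/\ell^2$ is integrable on $(0,R)$ with respect to $\dd\rho/\rho$. Therefore
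\[
\Lambda(r,R) \ge \frac{\lambda}{n} \log\log\frac1r - C,
\]
and \eqref{eq:modulus} follows from \eqref{eq:osc1}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
In (a), we have $Df=0$ a.e.\ on $\{J_f=0\}$, so \eqref{eq:loss} holds a.e.\ in $\Omega$ with $K = K_I^{1/(n-1)}$. By H\"older's inequality, $f \in W^{1,n-1}_\loc(\Omega,\R^n)$, and Theorem \ref{thm:main} applies. In case (i), $J_f=0$ a.e., and so $f$ is constant. In (b), Theorem \ref{thm:main} gives $J_f>0$ a.e., and the claim follows from \eqref{eq:loss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Let $h = \abs{\cof f}$. We have $J_f \le h^{n'}$, and $t^{1/(n-1)}h \le h^{n'}$ on $\{h>t\}$. Hence \eqref{eq:natural} implies the hypotheses of Proposition \ref{prop:div}, and Theorem \ref{thm:core} gives the claim.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:natural}]
Suppose that (i) fails. As in the previous proof, Theorem \ref{thm:core} applies. We use Lemma \ref{lem:orlicz}(a) with $\Psi(t) = \lambda t^{\gamma_n}$. For small $R$, it shows that $k \le C \log^{1/\gamma_n}(1/R)$ on a subset of $(R^2,R)$ whose $\dd\rho/\rho$-measure is at least $\frac12\log(1/R)$. Since $1/\gamma_n = 1 + 1/(n(n-2))$, we obtain
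\[
\Lambda(R^2,R)^{-n(n-2)} \le C \log(1/R).
\]
We apply \eqref{eq:osc2} with $R = 2^{-j}$ and $r = R^2$, and sum over $j \ge j_0$ for a large $j_0$. This gives
\[
\sum_{j \ge j_0} \frac1j \Bigl[ \essosc_{B(4^{-j})} f_i \Bigr]^n \le C \int_{B(2^{1-j_0})} \abs{\cof f}^{n'} < \infty .
\]
The oscillations are non-increasing in $j$, so they tend to zero. Hence $f$ has a continuous representative, and Lemma \ref{lem:top} gives (ii). The sharpness of $\gamma_n$ is shown in Example \ref{ex:segment}.
\end{proof}

\section{Sharpness}\label{sect:examples}

The radial maps in the first example are standard; see \cite{KKMOZ,HK}.

\begin{ex}[The divergence condition and the modulus of continuity]
For a continuous function $K \ge 1$ on $(0,r_0]$, let
\[
f(x) = \frac{x}{\abs{x}} \exp\Bigl( -\int_{\abs{x}}^{r_0} \frac{\dd\rho}{\rho K(\rho)} \Bigr), \qquad 0<\abs{x}<r_0 .
\]
Then $f \in W^{1,p}$ for all $p<n$, $J_f \in L^1$, and $\abs{Df}^n = K(\abs{x})J_f$. Take $r_0$ small. If the integral in \eqref{eq:Psi} converges and $K(\rho) = \Psi^{-1}(\log(1/\rho))$, then $\exp(\Psi(K))$ is integrable, but $\abs{f}$ is bounded away from zero. Thus $f$ has no continuous representative. If instead $\lambda K(\rho) = n\log(1/\rho) - 2\log\log(1/\rho)$, then $\exp(\lambda K)$ is integrable and $\abs{f(x)}$ is comparable to $\log^{-\lambda/n}(1/\abs{x})$.
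\end{ex}

\begin{ex}[The Sobolev exponent]
Let $n \ge 3$ and $1 \le p<n-1$. Let $f$ be the identity on a closed cube $S$. Subdivide the Whitney cubes of $\R^n \setminus S$ to obtain a triangulation by uniformly non-degenerate simplices, whose diameters are comparable to their distances from $S$. On each $n$-simplex $\sigma$, let $f$ be the radial projection from the barycenter onto $\partial\sigma$, followed in each facet by the radial projection from its barycenter onto its relative boundary. These definitions agree on common faces.

In $\sigma$, the map $f$ is locally Lipschitz outside the union $L$ of $n+1$ segments, and $\abs{Df} \le C \operatorname{diam}\sigma/\dist(\cdot,L)$. Since $p<n-1$, we get $\int_\sigma \abs{Df}^p \le C m_n(\sigma)$. As also $\abs{f(x)-x} \le C\dist(x,S)$, it follows that $f \in W^{1,p}_\loc(\R^n,\R^n)$. Outside $S$, the values of $f$ lie in the $(n-2)$-skeleton, and so $\cof f = 0$ a.e.\ there. Thus \eqref{eq:inner} holds with $K \equiv 1$, while $J_f = \mathbf{1}_S$ and $f$ is discontinuous.
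\end{ex}

\begin{ex}[The exponent in Theorem \ref{thm:dichotomy}]
The Lipschitz map $f(x) = (\abs{x}-1)^+ x/\abs{x}$ vanishes on $\B^n$ and has a positive Jacobian for $\abs{x}>1$. There, \eqref{eq:inner} holds with $K^{n-1} = \abs{x}/(\abs{x}-1)$. Taking $K=1$ on the closed unit ball, we have $K \in L^p_\loc(\R^n)$ for every $p<n-1$.
\end{ex}

\begin{ex}[The exponent $\gamma_n$]\label{ex:segment}
Let $n \ge 3$ and $0<\gamma<\gamma_n$. We construct a map that stretches the origin into a segment. Choose $b > 1/(n(n-2))$ with $\gamma(1+b)<1$, and let $w(r) = \log^{-(n-1)b}(1/r)$. Let $\phi \colon \R \to \R$ be smooth, non-decreasing and non-constant, with $\phi'$ supported in $[-1/2,1/2]$. Writing $r=\abs{x}$, define
\[
f(x) = w(r) \frac{x}{r} + \phi\Bigl(\frac{x_n}{r}\Bigr) e_n
\]
in a ball about the origin, so small that $rw' \le w \le 1$. The map is smooth away from the origin, and $\abs{Df} \le C/r$, so $f \in W^{1,p}$ for all $p<n$. Its radial limits at the origin fill a segment, so it has no continuous representative.

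Put $c = x_n/r$ and $s = \sqrt{1-c^2}$, and write $e_n = c\,x/r + s\tau$ with a unit vector $\tau \perp x$. Let $\mu = w + s^2\phi'(c)$. In an orthonormal basis that begins with $x/r$ and $\tau$,
\[
Df = \begin{pmatrix} w' & sc\,\phi'(c)/r \\ 0 & \mu/r \end{pmatrix} \oplus \frac{w}{r} I_{n-2}.
\]
We have $rw' \le w \le \mu \le C$, and $\abs{sc\,\phi'(c)} \le \mu$ by the choice of $\spt\phi'$. Hence
\[
J_f = w' \mu\, w^{n-2} r^{1-n}>0 \qquad\text{and}\qquad \abs{Df^{-1}} \le C/w' .
\]
It follows that
\[
\abs{\cof f}^{n'} \le C \bigl(w^{n-2} r^{1-n}\bigr)^{n'} = C r^{-n} \log^{-n(n-2)b}(1/r),
\]
which is integrable. Moreover, \eqref{eq:inner} holds with
\[
K = \bigl(\abs{Df^{-1}}^n J_f\bigr)^{\frac{1}{n-1}} \le C\, \frac{w^{\frac{n-2}{n-1}}}{r w'} \le C \log^{1+b}(1/r).
\]
Since $\gamma(1+b)<1$, the function $\exp(\lambda K^\gamma)$ is integrable for every $\lambda>0$. Thus $f$ satisfies \eqref{eq:natural}, but neither (i) nor (ii).
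\end{ex}

\begin{thebibliography}{99}

\bibitem{Ba} J.~M. Ball, Convexity conditions and existence theorems in nonlinear elasticity, \emph{Arch. Rational Mech. Anal.} 63 (1977).

\bibitem{CMR} D.~Cruz-Uribe, K.~Moen and S.~Rodney, Matrix $A_p$ weights, degenerate Sobolev spaces, and mappings of finite distortion, arXiv:1505.00699.

\bibitem{DS1} C.~De~Lellis and E.~Spadaro, $Q$-valued functions revisited, \emph{Mem. Amer. Math. Soc.} 211 (2011), no.~991.

\bibitem{DS2} C.~De~Lellis and E.~Spadaro, Multiple valued functions and integral currents, \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)} 14 (2015).

\bibitem{EG} L.~C. Evans and R.~F. Gariepy, \emph{Measure theory and fine properties of functions}, CRC Press, 1992.

\bibitem{GIOV} F.~Giannetti, T.~Iwaniec, J.~Onninen and A.~Verde, Estimates of Jacobians by subdeterminants, \emph{J. Geom. Anal.} 12 (2002).

\bibitem{HK} S.~Hencl and P.~Koskela, \emph{Lectures on mappings of finite distortion}, Lecture Notes in Math. 2096, Springer, 2014.

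\bibitem{IKO} T.~Iwaniec, P.~Koskela and J.~Onninen, Mappings of finite distortion: monotonicity and continuity, \emph{Invent. Math.} 144 (2001).

\bibitem{IM} T.~Iwaniec and G.~Martin, \emph{Geometric function theory and non-linear analysis}, Oxford University Press, 2001.

\bibitem{KO} I.~Kangasniemi and J.~Onninen, Continuity for Sobolev mappings with null Lagrangian bounds, arXiv:2509.20326.

\bibitem{KOZ} I.~Kangasniemi, J.~Onninen and Y.~Zhu, Values of finite distortion: Reshetnyak's theorem, the Liouville theorem, and the Lusin (N)-property, arXiv:2602.03254.

\bibitem{KKM} J.~Kauhanen, P.~Koskela and J.~Mal\'y, Mappings of finite distortion: discreteness and openness, \emph{Arch. Ration. Mech. Anal.} 160 (2001).

\bibitem{KKMOZ} J.~Kauhanen, P.~Koskela, J.~Mal\'y, J.~Onninen and X.~Zhong, Mappings of finite distortion: sharp Orlicz-conditions, \emph{Rev. Mat. Iberoam.} 19 (2003).

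\bibitem{KOmod} P.~Koskela and J.~Onninen, Mappings of finite distortion: the sharp modulus of continuity, \emph{Trans. Amer. Math. Soc.} 355 (2003).

\bibitem{MV} J.~J. Manfredi and E.~Villamor, Mappings with integrable dilatation in higher dimensions, \emph{Bull. Amer. Math. Soc.} 32 (1995).

\bibitem{MRV} O.~Martio, S.~Rickman and J.~V\"ais\"al\"a, Definitions for quasiregular mappings, \emph{Ann. Acad. Sci. Fenn. Ser. A I} 448 (1969).

\bibitem{MQY} S.~M\"uller, T.~Qi and B.~S. Yan, On a new class of elastic deformations not allowing for cavitation, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 11 (1994).

\bibitem{On} J.~Onninen, Mappings of finite distortion: minors of the differential matrix, \emph{Calc. Var. Partial Differential Equations} 21 (2004).

\bibitem{OZmod} J.~Onninen and X.~Zhong, A note on mappings of finite distortion: the sharp modulus of continuity, \emph{Michigan Math. J.} 53 (2005).

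\bibitem{OZ} J.~Onninen and X.~Zhong, Mappings of finite distortion: a new proof for discreteness and openness, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 138 (2008).

\bibitem{Ra} K.~Rajala, Reshetnyak's theorem and the inner distortion, \emph{Pure Appl. Math. Q.} 7 (2011).

\bibitem{Re} Yu.~G. Reshetnyak, \emph{Space mappings with bounded distortion}, Transl. Math. Monogr. 73, American Mathematical Society, 1989.

\bibitem{Sv} V.~\v{S}ver\'ak, Regularity properties of deformations with finite energy, \emph{Arch. Rational Mech. Anal.} 100 (1988).

\bibitem{TY} C.~J. Titus and G.~S. Young, The extension of interiority, with some applications, \emph{Trans. Amer. Math. Soc.} 103 (1962).

\end{thebibliography}

\end{document}
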